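\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rgr}{r.grade}
\DeclareMathOperator{\gd}{G-dim}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Linkage and the conditions for G-dimension zero]
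{Linkage and the independence of the conditions for Gorenstein dimension zero over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Linkage of modules, Gorenstein dimension, reduced grade, totally reflexive module, associated primes}
\subjclass[2020]{13D07, 13D05, 13C40}

\begin{abstract}
A module has Gorenstein dimension zero when it is reflexive and both it and its dual have infinite reduced grade. We show that reflexivity cannot be omitted over commutative rings, even over an Artinian local ring of length $12$. This completes the answer to a question of Avramov and Martsinkovsky. Over a Cohen--Macaulay ring of dimension one, each of the infinitely many vanishing conditions for Gorenstein dimension zero is shown to be independent of all the others. Both results come from a construction which realizes linear recurrences in the modules $\Ext^i_R(M,R)$. It also shows that these modules can have infinitely many associated primes altogether, which answers a question of Vasconcelos.
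\end{abstract}

\maketitle

\section{Introduction}

In the theory of Auslander and Bridger \cite{AB}, a finite module $M$ over a Noetherian ring $R$ has Gorenstein dimension zero if it satisfies three conditions, where $M^*=\Hom_R(M,R)$:
\begin{itemize}
\item[(G1)] $\Ext^i_R(M,R)=0$ for all $i>0$;
\item[(G2)] $\Ext^i_R(M^*,R)=0$ for all $i>0$;
\item[(G3)] the evaluation map $e_M:M\to M^{**}$ is bijective.
\end{itemize}
Avramov and Martsinkovsky \cite{AM} asked whether these conditions are independent. Jorgensen and \c{S}ega \cite{JS2} proved, with a commutative Artinian ring, that neither (G1) nor (G2) follows from the other two. Ringel and Zhang \cite{RZ} did the same for (G3) with a non-commutative algebra, and they record the commutative case as an open problem \cite[1.7]{RZ}. The recent counterexample to the strong Nakayama conjecture \cite{O} supplies non-zero modules with $\Ext^i(M,R)=0$ for all $i\geq0$, and hence further non-commutative examples. No such module exists over a commutative Noetherian ring. In this paper we solve the commutative problem.

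In related work, Dibaei and Sadeghi \cite{DS} study a module through the reduced grade of its linked module $\lambda M=\Omega\Tr M$, and use the functors $\T_n=\Tr\Omega^{n-1}$ to move Ext modules from one degree to another. Their setting is that of finite Gorenstein dimension, in which $M$ and $\lambda M$ constrain each other strongly. On free resolutions, linkage amounts to transposing matrices. We construct rings over which a sequence of matrices is exact, while the transposed sequence fails to be exact at prescribed places.

In section 2, we describe how $\T_n$ acts on modules of infinite reduced grade, and how such modules arise from acyclic complexes.

Section 3 contains the construction. Given a linearly recurrent sequence $(u_i)$ in a ring $V$, we produce a finite free commutative $V$-algebra $R$ and an acyclic complex of free $R$--modules whose dual has cohomology $V/u_iV\oplus(0:_Vu_{i+1})$ in degree $i$ (Theorem \ref{real}).

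In section 4, we obtain a module with (G1) and (G2) but not (G3) over a commutative local ring of length $12$ (Theorem \ref{artin}). In dimension one much more holds. Over a single Cohen--Macaulay ring, the sets of positive degrees in which $\Ext^i_R(M,R)$ and $\Ext^i_R(\Tr M,R)$ are non-zero can be any two finite sets (Theorem \ref{single}). This is impossible for graded modules over graded Artinian rings (Proposition \ref{graded}).

Section 5 concerns infinitely many non-zero Ext modules. Vasconcelos \cite{V} asked whether $\bigcup_i\Ass_R\Ext^i_R(M,R)$ is always finite; see also \cite{P}. Theorem \ref{ass} gives a counterexample over a complete local ring of dimension two, and we know of no earlier one. In characteristic $p$, we find a module with $\Ext^i_R(M,R)\ne0$, for $i>0$, exactly when $i$ is a power of $p$ (Proposition \ref{gaps}).

Several ingredients are borrowed. For recurrences of order one, the ring $B$ of section 3 is a ring of Gasharov and Peeva \cite{GP}. Complexes of $2\times2$ matrices involving the powers of a scalar, tested against short modules, are used by Jorgensen and \c{S}ega \cite{JS1,JS2}. Hughes, Jorgensen and \c{S}ega \cite{HJS} give an acyclic complex of this shape whose dual has cohomology in every degree. Exactness which fails for just one power of a scalar is the mechanism of \cite{RZ}. The new step is Lemma \ref{test}, which confines such a failure to the transposed complex.\\

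All rings below are commutative and Noetherian, and all modules are finitely generated. In the rest of this section $R$ is local. We write $M\approx N$ if $M$ and $N$ are isomorphic up to free summands, and call $M$ \emph{stable} if it has no non-zero free summand.

A minimal free presentation $P_1\to P_0\to M\to0$ defines the transpose by the exact sequence
\begin{equation}\label{tr}
0\longrightarrow M^*\longrightarrow P_0^*\longrightarrow P_1^*\longrightarrow\Tr M\longrightarrow0.
\end{equation}
Any other free presentation gives the same module up to free summands, and $\Tr\Tr M\approx M$. By \cite{AB}, there is an exact sequence
\begin{equation}\label{ev}
0\longrightarrow\Ext^1_R(\Tr M,R)\longrightarrow M\overset{e_M}{\longrightarrow}M^{**}\longrightarrow\Ext^2_R(\Tr M,R)\longrightarrow0.
\end{equation}
Let $\Omega$ denote the syzygy in a minimal free resolution, and put $\lambda=\Omega\Tr$ and $\T_n=\Tr\Omega^{n-1}$. From (\ref{tr}) we get, for $i>0$,
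\begin{equation}\label{shift}
\Ext^i_R(\lambda M,R)\cong\Ext^{i+1}_R(\Tr M,R),\qquad
\Ext^i_R(M^*,R)\cong\Ext^{i+2}_R(\Tr M,R).
\end{equation}

\begin{defn}
For an $R$--module $M$, set
$$E(M)=\{i>0\mid\Ext^i_R(M,R)\neq0\}.$$
The \emph{reduced grade} of $M$ is $\rgr(M)=\inf E(M)$. Following \cite{MS}, $M$ is \emph{horizontally linked} if $M\cong\lambda^2M$.
\end{defn}

By (\ref{ev}) and (\ref{shift}), the three conditions take the following form:
\begin{equation}\label{dict}
\begin{split}
\text{(G1)}&\iff E(M)=\emptyset,\\
\text{(G2)}&\iff E(\Tr M)\subseteq\{1,2\},\\
\text{(G3)}&\iff E(\Tr M)\cap\{1,2\}=\emptyset.
\end{split}
\end{equation}
We need two known results.

\begin{thm}[{\cite[Theorem 2 and Proposition 3]{MS}}]\label{MS}
The horizontally linked $R$--modules are precisely the stable modules $M$ with $1\notin E(\Tr M)$.
\end{thm}

\begin{thm}[{\cite{AB}}]\label{AB}
If $M\neq0$ and $\gd_R(M)<\infty$, then
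$$\gd_R(M)=\sup\{i\mid\Ext^i_R(M,R)\neq0\}=\depth R-\depth_R(M).$$
\end{thm}

\section{Transposes of modules of infinite reduced grade}

In this section $R$ is local. The first lemma is a variant of \cite[Lemma 2.8]{DS}. It lets us move a non-zero Ext module to any degree.

\begin{lem}\label{move}
Let $W$ be an $R$--module with $\rgr(W)=\infty$, and let $n>0$. Then $\rgr(\Omega^{n-1}W)=\infty$ and
$$\Ext^i_R(\T_nW,R)\cong
\begin{cases}
0,&1\leq i<n,\\
\Ext^{i-n+1}_R(\Tr W,R),&i\geq n.
\end{cases}$$
\end{lem}

\begin{proof}
The first assertion is clear, and so is the second when $n=1$. Let $n\geq2$ and let $P$ be a minimal free resolution of $W$. Since $\rgr(W)=\infty$, the sequence
$$P_0^*\longrightarrow P_1^*\longrightarrow\cdots\longrightarrow P_n^*\longrightarrow\T_nW\longrightarrow0$$
is exact, so it begins a free resolution of $\T_nW$. For $1\leq i<n$, dualizing gives $\Ext^i_R(\T_nW,R)\cong\HH_{n-i}(P)=0$. The same sequence exhibits $\Tr W=\coker(P_0^*\to P_1^*)$ as an $(n-1)$th syzygy of $\T_nW$. This gives the formula for $i\geq n$.
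\end{proof}

Let $T$ be a complex of finite free modules with differentials $d_i:T_i\to T_{i-1}$, $i\in\ZZ$. Its dual $T^*$ has $T_i^*$ in cohomological degree $i$. We use the notation
\begin{equation}\label{LW}
L_j=\coker(d_{j+1}),\qquad W_j=\coker(d_{j+1}^*).
\end{equation}
Thus $\Tr L_j\approx W_j$ and $\Tr W_j\approx L_j$.

\begin{lem}\label{cx}
Assume that $T$ is acyclic, and let $j\in\ZZ$.
\begin{itemize}
\item[(i)] $\Ext^i_R(L_j,R)\cong\HH^{i+j}(T^*)$ for all $i>0$.
\item[(ii)] If $\HH^i(T^*)=0$ for all $i\leq j$, then $\rgr(W_j)=\infty$.
\end{itemize}
\end{lem}

\begin{proof}
(i). The complex $\cdots\to T_{j+1}\to T_j$ is a free resolution of $L_j$.

(ii). By assumption, $\cdots\to T_{j-1}^*\to T_j^*\to T_{j+1}^*$ is a free resolution of $W_j$. Its dual $T_{j+1}\to T_j\to T_{j-1}\to\cdots$ is exact at every $T_i$ with $i\leq j$.
\end{proof}

\section{Linear recurrences and Ext modules}

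Throughout this section $V$ is a non-zero ring, not necessarily local.

\begin{defn}
A sequence $(c_i)_{i\in\ZZ}$ in $V$ is \emph{linearly recurrent of order $m\geq1$} if there are a free $V$--module $X$ of rank $m$, an automorphism $A$ of $X$, an element $\xi\in X$ and a linear form $\varphi:X\to V$ such that $c_i=\varphi(A^i\xi)$ for all $i$.
\end{defn}

For example, $(cq^i)$ has order one when $q$ is a unit. A sum of linearly recurrent sequences is linearly recurrent, and the orders add. In particular, every linearly recurrent sequence is of the form $(1+c_i)$ with $(c_i)$ linearly recurrent.

Fix $X,A,\xi,\varphi$ as in the definition and put $\xi_i=A^i\xi$. Define a graded $V$-algebra $B=B_0\oplus B_1\oplus B_2$ by
$$B_0=V,\qquad B_1=Vv\oplus Vy\oplus Vz\oplus X,\qquad B_2=V\,vy\oplus V\,vz\oplus vX.$$
Here $v,y,z,vy,vz$ are basis elements and $vX$ is a copy of $X$. The symmetric product $B_1\times B_1\to B_2$ is given by the notation and by the rules
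\begin{equation}\label{rules}
v^2=y^2=z^2=0,\quad yX=X^2=0,\quad zy=-vy,\quad z\eta=-v(A\eta)\ \ (\eta\in X).
\end{equation}
It is associative because all triple products in $B_1$ are zero. The modules $B_1$ and $B_2$ are free of ranks $m+3$ and $m+2$.

Let $C_i=B^2$, and let $d_i:C_i\to C_{i-1}$ act on columns by
\begin{equation}\label{matrix}
d_i=\begin{pmatrix}v&\xi_i\\y&z\end{pmatrix}.
\end{equation}
By (\ref{rules}),
$$d_id_{i+1}=\begin{pmatrix}v^2+\xi_iy&v\xi_{i+1}+z\xi_i\\vy+zy&y\xi_{i+1}+z^2\end{pmatrix}=0.$$
So $C$ is a complex. The differentials of $\Hom_B(C,B)$ are the transposed matrices $d_i^{\,t}$.

\begin{lem}\label{base}
As complexes of $V$--modules, both $C$ and $\Hom_B(C,B)$ are split exact.
\end{lem}

\begin{proof}
Each of the two complexes is a direct sum of complexes
\begin{equation}\label{strand}
0\longrightarrow B_0^2\longrightarrow B_1^2\longrightarrow B_2^2\longrightarrow0,
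\end{equation}
whose maps are consecutive differentials. The first map has a left inverse, which takes the coefficient of $v$ in the first coordinate and the coefficient of $z$ in the second.

We check that the second map is onto. Let $\eta\in X$. Multiplying the columns $a=(v,y)$ and $b=(\xi_i,z)$ of $d_i$ by elements of $B_1$ gives
\begin{gather*}
\eta a=(v\eta,0),\qquad ya=(vy,0),\qquad va=(0,vy),\\
\eta b=(0,-v(A\eta)),\qquad za=(vz,-vy),\qquad vb=(v\xi_i,vz).
\end{gather*}
For the columns $a'=(v,\xi_i)$ and $b'=(y,z)$ of $d_i^{\,t}$ we get
\begin{gather*}
\eta a'=(v\eta,0),\qquad ya'=(vy,0),\qquad yb'=(0,-vy),\\
\eta b'=(0,-v(A\eta)),\qquad za'=(vz,-v\xi_{i+1}),\qquad vb'=(vy,vz).
\end{gather*}
As $A$ is invertible, each list spans $B_2^2$.

The kernel of the second map is therefore projective of constant rank $2(m+3)-2(m+2)=2$. It contains the image of $B_0^2$ as a direct summand of rank $2$, so the two are equal. Hence (\ref{strand}) is split exact.
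\end{proof}

Next we define a module which distinguishes $d_i$ from $d_i^{\,t}$. Let $N=N_0\oplus N_1$ with $N_0=N_1=V^2$. We require $B_1N_1=B_2N=0$, so any $V$-linear map $B_1\to\Hom_V(N_0,N_1)$ makes $N$ a $B$--module. We choose
\begin{equation}\label{action}
v\mapsto\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
y\mapsto\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
z\mapsto\begin{pmatrix}0&1\\1&1\end{pmatrix},\quad
\eta\mapsto\begin{pmatrix}0&\varphi(\eta)\\0&0\end{pmatrix}.
\end{equation}

\begin{lem}\label{test}
For every $i\in\ZZ$ the following hold.
\begin{itemize}
\item[(i)] The map $N_0^2\to N_1^2$ induced by $d_i$ is bijective.
\item[(ii)] In suitable bases, the map $N_0^2\to N_1^2$ induced by $d_i^{\,t}$ is the diagonal matrix with entries $1,1,1,1+c_i$.
\end{itemize}
\end{lem}

\begin{proof}
Write $I,Y,Z$ for the first three matrices in (\ref{action}), and $U$ for the transpose of $Y$. Then $\xi_i$ acts as $c_iU$, and the two maps are the block matrices
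$$\begin{pmatrix}I&c_iU\\Y&Z\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}I&Y\\c_iU&Z\end{pmatrix}.$$
Row and column operations reduce them to the direct sum of $I$ with
$$Z-c_iYU=\begin{pmatrix}0&1\\1&1-c_i\end{pmatrix}\qquad\text{and}\qquad Z-c_iUY=\begin{pmatrix}-c_i&1\\1&1\end{pmatrix},$$
respectively. The first matrix has determinant $-1$. The second has an entry equal to $1$ and determinant $-(1+c_i)$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{real}
Let $(c_i)_{i\in\ZZ}$ be a linearly recurrent sequence of order $m$ in $V$, and set $u_i=1+c_i$. There are a graded commutative $V$-algebra $R=V\oplus R_1\oplus R_2$, with $R_1$ and $R_2$ free of ranks $m+5$ and $m+4$, and a complex $T$ of free $R$--modules of rank $2$, whose differentials have entries in $R_1$, with the following properties.
\begin{itemize}
\item[(i)] $T$ is acyclic, and it is split exact as a complex of $V$--modules.
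\item[(ii)] As a complex of $V$--modules, $T^*$ is the direct sum of a split exact complex and the complexes $V\overset{u_i}{\longrightarrow}V$, $i\in\ZZ$, placed in degrees $i-1$ and $i$. In particular,
$$\HH^i(T^*)\cong V/u_iV\oplus(0:_Vu_{i+1}).$$
\item[(iii)] If $u_{i+1}$ is a non-zero-divisor, then $\HH^i(T^*)\cong R/(R_++u_iR)$ as $R$--modules, where $R_+=R_1\oplus R_2$.
\end{itemize}
\end{thm}

\begin{proof}
Let $R=B\ltimes N$ be the trivial extension, graded by $R_1=B_1\oplus N_0$ and $R_2=B_2\oplus N_1$. Let $T=C\otimes_BR$. As complexes of $B$--modules,
$$T\cong C\oplus(C\otimes_BN),\qquad T^*\cong\Hom_B(C,B)\oplus\Hom_B(C,N).$$
The first summands are split exact over $V$ by Lemma \ref{base}. In the second summands, every differential kills $N_1^2$ and sends $N_0^2$ into $N_1^2$. Hence $C\otimes_BN$ is the direct sum of the two-term complexes of Lemma \ref{test}(i), and $\Hom_B(C,N)$ is the direct sum of those of Lemma \ref{test}(ii). The map $d_i^{\,t}$ goes from degree $i-1$ to degree $i$. This proves (i) and (ii).

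If $u_{i+1}$ is a non-zero-divisor, then $\HH^i(T^*)\cong V/u_iV$, and every class is represented by an element of $N_1^2\subseteq R_2^2$. Such elements are killed by $R_+$, and (iii) follows.
\end{proof}

If $(V,\fn)$ is local, then $R$ is local with maximal ideal $\fn\oplus R_+$. It has the same dimension and depth as $V$, and it is complete when $V$ is. By (i), each $L_j$ is then free over $V$. Moreover, $L_j$ embeds in $R_+T_{j-1}$, so it is torsionless and is killed by $R_2$. Thus $L_j$ is horizontally linked by (\ref{ev}) and Theorem \ref{MS}.

Most of our examples belong to one family.

\begin{exam}\label{family}
Let $q\in V$ be a unit and let $c\in V$. Take $X=Vx$, $A=q$, $\xi=x$ and $\varphi(x)=-c$, so that
$$u_i=1-cq^i,\qquad d_i=\begin{pmatrix}v&q^ix\\y&z\end{pmatrix}.$$
Denote the resulting ring by $R(V;q,c)$. It is free of rank $12$ over $V$. If $e,f$ is the standard basis of $N_0$, then $R(V;q,c)$ is the quotient of $V[v,x,y,z,e,f]$ by all cubic monomials and the quadrics
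\begin{gather*}
v^2,\quad x^2,\quad y^2,\quad z^2,\quad xy,\quad y(v+z),\quad x(qv+z),\quad e^2,\quad ef,\quad f^2,\\
xe,\quad yf,\quad ye-vf,\quad ze-vf,\quad zf-ve-vf,\quad xf+c\,ve.
\end{gather*}
\end{exam}

\section{Independence of the conditions for G-dimension zero}

We begin with the solution of the problem stated in the introduction. The hypothesis on $k$ below holds exactly when $k$ is not algebraic over a finite field. One may take $k=\mathbb{Q}$ and $q=2$.

\begin{thm}\label{artin}
Let $k$ be a field and let $q\in k^\times$ have infinite order. Then $R=R(k;q,1)$ is a commutative local ring of length $12$ with $\fm^3=0$, and the $R$--module
$$M=\coker\begin{pmatrix}v&y\\q^{-1}x&z\end{pmatrix}$$
satisfies \emph{(G1)} and \emph{(G2)} but not \emph{(G3)}. The kernel and the cokernel of $e_M$ are both isomorphic to $k$.
\end{thm}

\begin{proof}
Here $u_i=1-q^i$ vanishes only for $i=0$. By Theorem \ref{real}(ii), $\HH^i(T^*)$ is $k$ for $i=-1,0$ and is zero otherwise. In the notation (\ref{LW}) we have $M=W_{-2}$, so $E(M)=\emptyset$ by Lemma \ref{cx}(ii). Since $\Tr M\approx L_{-2}$, Lemma \ref{cx}(i) gives
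$$\Ext^i_R(\Tr M,R)\cong\HH^{i-2}(T^*)\qquad\text{for all } i>0.$$
Thus $E(\Tr M)=\{1,2\}$, and both non-zero modules are $k$. Now apply (\ref{dict}) and (\ref{ev}).
\end{proof}

Together with \cite{JS2}, this shows that (G1), (G2) and (G3) are independent over commutative Artinian local rings.

There is a finer form of the question. Gorenstein dimension zero is the conjunction of the conditions $i\notin E(M)$ and $i\notin E(\Tr M)$, for all $i>0$. In Theorem \ref{artin} two of them fail. In positive depth, any finite collection of them can be the set of failures.

\begin{thm}\label{single}
Let $(V,\fn)$ be a local ring, let $t\in\fn$ be a non-zero-divisor, and let $q\in V$ be a unit whose residue class has infinite order. Set $R=R(V;q,1+t)$. For any finite sets $F,F'$ of positive integers, there is a stable $R$--module $M$ with
$$E(M)=F\qquad\text{and}\qquad E(\Tr M)=F'.$$
Each non-zero module among $\Ext^i_R(M,R)$ and $\Ext^i_R(\Tr M,R)$, $i>0$, is isomorphic to $V/tV$.
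\end{thm}

\begin{proof}
The element $u_i=1-(1+t)q^i$ is a unit for $i\neq0$, and $u_0=-t$. By Theorem \ref{real}, $\HH^0(T^*)\cong V/tV$ and the other cohomology modules vanish. Set $W=W_{-1}$. By Lemma \ref{cx},
$$E(W)=\emptyset,\qquad E(\Tr W)=\{1\},\qquad\Ext^1_R(\Tr W,R)\cong V/tV.$$
For every $n>0$, Lemma \ref{move} now gives
$$E(\Omega^{n-1}W)=\emptyset,\qquad E(\T_nW)=\{n\},\qquad\Ext^n_R(\T_nW,R)\cong V/tV.$$
Up to free summands, $\Omega^{n-1}W$ and $\T_nW$ are transposes of each other. So we may take for $M$ the module
$$\bigoplus_{n\in F}\T_nW\ \oplus\ \bigoplus_{n\in F'}\Omega^{n-1}W$$
with its free summands removed.
\end{proof}

\begin{cor}\label{linked}
There is a complete Cohen--Macaulay local ring $R$ of dimension one for which the following statements hold.
\begin{itemize}
\item[(i)] Some horizontally linked module $M$ satisfies \emph{(G1)} and \emph{(G2)}, and $e_M$ is injective but not surjective.
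\item[(ii)] Some module $M$ satisfies \emph{(G1)} and \emph{(G2)}, and $e_M$ is surjective but not injective.
\item[(iii)] For any integers $a,b>0$, there is a horizontally linked module $M$, of G-dimension zero on the punctured spectrum, with $\rgr(M)=a$ and $\rgr(\lambda M)=b$.
\end{itemize}
\end{cor}

\begin{proof}
Apply Theorem \ref{single} with $V=\mathbb{Q}[[t]]$ and $q=2$. For $(F,F')$ take $(\emptyset,\{2\})$, $(\emptyset,\{1\})$ and $(\{a\},\{b+1\})$, respectively. The assertions follow from (\ref{ev}), (\ref{shift}), (\ref{dict}) and Theorem \ref{MS}. In (iii), all the Ext modules in positive degrees have finite length, so they vanish after localizing at a non-maximal prime.
\end{proof}

In (iii), $\lambda M$ is a non-zero syzygy and so has depth one. Hence the formula of \cite[Proposition 2.2]{DS}, which expresses $\rgr(M)$ through the depths of $\lambda M$, does need its hypothesis of finite G-dimension. The next result shows that the depth formula of Theorem \ref{AB} can fail by the whole dimension of the ring, even when (G1) and (G2) hold. For the relation between depth formulas and the vanishing of Ext in general, see \cite{KLS}.

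\begin{cor}\label{depth}
For every $d\geq1$, there are a Cohen--Macaulay local ring $R$ of dimension $d$ and an $R$--module $M$ of depth zero with $\rgr(M)=\rgr(M^*)=\infty$.
\end{cor}

\begin{proof}
Let $V=\mathbb{Q}[[t_1,\dots,t_d]]$ and $R^{(j)}=R(V;2,1+t_j)$. Over $R^{(j)}$, let $W^{(j)}$ be the module $W=\coker(d_0^*)$ from the proof of Theorem \ref{single}. The modules $W^{(j)}$ and $(W^{(j)})^*\cong\ker(d_0)$ have the free resolutions
$$P^{(j)}:\ \cdots\to T_{-1}^*\to T_0^*\qquad\text{and}\qquad Q^{(j)}:\ \cdots\to T_2\to T_1.$$
Regard these as complexes of $V$--modules. By Theorem \ref{real}, $P^{(j)}$ is homotopy equivalent to the direct sum of a free module in degree zero and the Koszul complex on $t_j$. Each of $(P^{(j)})^*$, $Q^{(j)}$ and $(Q^{(j)})^*$ is homotopy equivalent to a free module in degree zero.

Let $R$, $M$, $P$ and $Q$ be the tensor products over $V$ of the $R^{(j)}$, $W^{(j)}$, $P^{(j)}$ and $Q^{(j)}$. The ring $R$ is local and finite free over $V$, hence Cohen--Macaulay of dimension $d$. Over $V$, the complex $P$ is homotopy equivalent to a direct sum of Koszul complexes on subsets of $\{t_1,\dots,t_d\}$, and the full set occurs. So $P$ is an $R$-free resolution of $M$, and the residue field is a $V$-direct summand of $M$. Thus $\depth_R(M)=0$.

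The complex $P^*\cong\bigotimes_j(P^{(j)})^*$ has cohomology only in degree zero. Therefore $\rgr(M)=\infty$ and $M^*\cong\bigotimes_j(W^{(j)})^*$. It follows that $Q$ is a free resolution of $M^*$. Its dual also has cohomology only in degree zero, so $\rgr(M^*)=\infty$.
\end{proof}

The two failures in Theorem \ref{artin} cannot be reduced to one by any graded Artinian example. The proof uses the Hilbert series identity of Avramov, Buchweitz and Sally \cite{ABS}, whose short derivation we include. We write $\ell$ for length.

\begin{prop}\label{graded}
Let $R$ be a non-negatively graded Artinian ring with $R_0$ a field, and let $M$ be a graded $R$--module. If $E(M)$ and $E(\Tr M)$ are finite, then
$$\sum_{i>0}(-1)^i\Big(\ell(\Ext^i_R(M,R))+\ell(\Ext^i_R(\Tr M,R))\Big)=0.$$
In particular, if $M$ satisfies \emph{(G1)} and \emph{(G2)}, then the kernel and the cokernel of $e_M$ have the same length.
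\end{prop}

\begin{proof}
Let $Y$ be a graded module with $E(Y)$ finite, and let $P$ be its minimal graded free resolution. Write $H$ for Hilbert series, and define $p_i$ by $H_{P_i}(\tau)=p_i(\tau)H_R(\tau)$. The degrees of the generators of $P_i$ tend to infinity. Hence $p=\sum_i(-1)^ip_i$ is a Laurent series in $\tau$, and $H_Y=pH_R$. Taking Euler characteristics of $P^*$ in each internal degree gives
$$\sum_{i\geq0}(-1)^iH_{\Ext^i_R(Y,R)}(\tau)=p(\tau^{-1})H_R(\tau).$$
After multiplication by $H_R(\tau^{-1})$, the right side becomes $H_Y(\tau^{-1})H_R(\tau)$ and both sides are Laurent polynomials. Setting $\tau=1$, we obtain
\begin{equation}\label{euler}
\sum_{i>0}(-1)^i\ell(\Ext^i_R(Y,R))=\ell(Y)-\ell(Y^*).
\end{equation}
Now let $P_1\to P_0\to M\to0$ be a minimal presentation. From (\ref{tr}) and the exact sequence $0\to(\Tr M)^*\to P_1\to P_0\to M\to0$ we get
$$\ell(M^*)-\ell(\Tr M)=\ell(P_0)-\ell(P_1)=\ell(M)-\ell((\Tr M)^*).$$
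So the right sides of (\ref{euler}) for $Y=M$ and $Y=\Tr M$ add up to zero. The last assertion follows from (\ref{ev}) and (\ref{dict}).
\end{proof}

\begin{rem}
Two refinements are not decided here. One is whether (G3) is independent over local rings whose residue field is algebraic over a finite field. The other is whether exactly one vanishing condition can fail over a commutative Artinian ring in the absence of a grading.
\end{rem}

\section{Associated primes and gaps of Ext modules}

Over a Gorenstein local ring only finitely many modules $\Ext^i_R(M,R)$ are non-zero, so the question of Vasconcelos has a positive answer there. The same is true for local rings of dimension at most one, which have only finitely many primes. It fails for Cohen--Macaulay rings of dimension two, over any residue field.

\begin{thm}\label{ass}
Let $k$ be any field and set $R=R(k[[s,t]];1+s,1+t)$, a complete Cohen--Macaulay local ring of dimension two. There are a horizontally linked maximal Cohen--Macaulay $R$--module $M$ and pairwise distinct primes $\fp_1,\fp_2,\dots$ of height one with
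$$\Ext^i_R(M,R)\cong R/\fp_i\qquad\text{for all } i>0.$$
In particular, $\bigcup_i\Ass_R\Ext^i_R(M,R)$ is infinite.
\end{thm}

\begin{proof}
Put $V=k[[s,t]]$, so that $u_i=1-(1+t)(1+s)^i$. The substitution $t\mapsto(1+s)^{-i}-1$ induces an isomorphism $V/u_iV\cong k[[s]]$. It sends $u_j$ to $1-(1+s)^{j-i}$, which is non-zero for $j\neq i$. Hence the ideals $u_iV$ are pairwise distinct primes of height one. Since $R_+$ is nilpotent and $R/R_+=V$, the same holds for the ideals $\fp_i=R_++u_iR$.

Take $M=L_0$. As noted after Theorem \ref{real}, it is horizontally linked and free over $V$, hence maximal Cohen--Macaulay. By Lemma \ref{cx}(i) and Theorem \ref{real}(iii), $\Ext^i_R(M,R)\cong R/\fp_i$ for $i>0$.
\end{proof}

\begin{cor}
For $R$ and $M$ as in Theorem \ref{ass}, the set of primes $\fp$ with $\gd_{R_\fp}(M_\fp)<\infty$ is not open in $\Spec R$.
\end{cor}

\begin{proof}
At the minimal prime $R_+$, all $u_i$ become units and $T^*$ becomes acyclic. By Lemma \ref{cx} and (\ref{dict}), $M$ has G-dimension zero there. At $\fp_i$, the module $M$ is maximal Cohen--Macaulay and $\Ext^i_R(M,R)$ is non-zero. By Theorem \ref{AB}, its G-dimension there is infinite. Finally $\bigcap_{i>0}\fp_i=R_+$, because a non-zero element of $k[[s,t]]$ has only finitely many prime divisors. So every closed set containing all $\fp_i$ contains $R_+$.
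\end{proof}

Our last application uses a recurrence of higher order, due to Lech \cite{L}. It shows that $E(M)$ need not be eventually periodic, and that a single module can have infinitely many non-zero Ext modules separated by arbitrarily long gaps.

\begin{prop}\label{gaps}
For every prime $p$, there are a complete Cohen--Macaulay local ring $R$ of dimension one and characteristic $p$, and a horizontally linked $R$--module $M$, such that
$$E(M)=\{1,p,p^2,p^3,\dots\}\qquad\text{and}\qquad\rgr(\lambda M)=\infty.$$
\end{prop}

\begin{proof}
Let $k=\mathbb{F}_p(w)$ and $V=k[[t]]$. The sequence $c_i=(1+w)^i-w^i+(t-2)$ is linearly recurrent of order three, and
$$u_i=1+c_i=a_i+t,\qquad\text{where } a_i=(1+w)^i-w^i-1\in k.$$
Every $u_i$ is a non-zero-divisor, and $u_i$ is a unit exactly when $a_i\neq0$.

We have $a_0=-1$, and for $i<0$ the function $a_i$ has a pole at $w=0$. For $i>0$, write $i=p^nr$ with $p\nmid r$. Then $(1+w)^i=(1+w^{p^n})^r$. If $r=1$, then $a_i=0$. If $r>1$, the coefficient of $w^{p^n}$ in $a_i$ is $r\neq0$. So $a_i=0$ if and only if $i=p^n$ for some $n\geq0$.

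Let $R$ and $T$ be given by Theorem \ref{real}. Then $\HH^i(T^*)\neq0$ exactly for $i=1,p,p^2,\dots$. Take $M=L_0$, which is horizontally linked. Lemma \ref{cx}(i) gives $E(M)$. Lemma \ref{cx}(ii) gives $E(\Tr M)=\emptyset$, and so $\rgr(\lambda M)=\infty$ by (\ref{shift}).
\end{proof}

\end{document}
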